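\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Corr}{Corr}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Fluctuations of the Number of Spin Clusters]{On the Number of Spin Clusters and its Correlation with the Energy in the Critical Planar Ising Model}
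\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the fluctuations of the number of spin clusters of the critical Ising model, on the square and on the triangular lattice. In a window of size $L$ this number has variance of order $L^2\log L$ and is asymptotically Gaussian. Both facts follow from a reduction principle: up to an error of variance $O(L^2)$, the cluster count is a negative multiple of the energy. On the triangular lattice the multiple is exactly $-1/12$, where $1/12$ is the logarithmic slope of Nienhuis' critical curve at the Ising point.
\end{abstract}

\maketitle

\begin{itemize}
\item \textbf{AMS Classification}: 60K35, 60F05, 82B20, 82B27.
\item \textbf{Keywords and Phrases}: Ising Model, Spin Clusters, Fermionic Chaos Expansion, Full Correlation, Loop $O(n)$ Model.
\end{itemize}

\section{Introduction and Main Results}

\subsection{Spin clusters and energy}

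Let $\G$ be the square or the triangular lattice, with edges of unit length and a site at the origin. Given spins $\sigma_y=\pm1$ on its sites, put $\omega_e=1$ if the endpoints of the edge $e$ have opposite spins, and $\omega_e=0$ otherwise. The critical Ising model assigns to $\sigma$ the formal weight $x^{\sum_e\omega_e}$, where
\[
x=\sqrt2-1\quad\text{(square lattice)},\qquad x=1/\sqrt3\quad\text{(triangular lattice)}.
\]
It has a unique infinite-volume Gibbs measure $\Pp$.

A \emph{spin cluster} is a maximal connected set of sites with the same spin. We fix a nonempty, bounded, open and convex set $D\subset\mathbb{C}$, write $D_L=LD$, and study
\[
\cN_L=\#\{\text{spin clusters, of either sign, contained in }D_L\}.
\]
Counting instead the clusters of the restriction of $\sigma$ to $D_L$ changes this number by a deterministic $O(L)$, which affects none of our results. We shall compare $\cN_L$ with the \emph{energy}
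\[
\cE_L=\sum_{e\in D_L}\omega_e ,
\]
where an edge is located at its midpoint. The energy is a sum of local terms, and its behaviour is classical (see \cite{Ons,Hou,Hec} for the variance and \cite{DeC,Jia} for Gaussian limits on cylinders). In the form we need, which is proved in Lemma \ref{energy}, $\cE_L$ is asymptotically normal and
\begin{equation}\label{varE}
\Var(\cE_L)=\kappa|D|L^2\log L+O(L^2),
\end{equation}
with $\kappa=2/\pi$ on the square lattice and $\kappa=6/\pi$ on the triangular one. The count $\cN_L$ is not a sum of local terms, since at criticality it receives contributions from clusters of all sizes up to $L$.

\subsection{Main results}

We show that a single linear combination of $\cN_L$ and $\cE_L$ is free of the logarithm in \eqref{varE}.

\begin{theorem}\label{main}
There is a constant $\lambda>0$, depending only on the lattice, such that, as $L\to\infty$,
\begin{equation}\label{red}
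\Var(\cN_L+\lambda\cE_L)=O(L^2).
\end{equation}
Consequently,
\[
\Var(\cN_L)=\lambda^2\kappa|D|L^2\log L+O\big(L^2\sqrt{\log L}\big),\qquad \Corr(\cN_L,\cE_L)=-1+O\Big(\frac1{\log L}\Big).
\]
On the triangular lattice $\lambda=1/12$, so that $\Var(\cN_L)\sim\frac{1}{24\pi}|D|L^2\log L$.
\end{theorem}

The limit law follows. Write $\widetilde X=(X-\E X)/\sd(X)$, where $\sd$ is the standard deviation, and let $d_W$ be the Wasserstein distance of order one.

\begin{theorem}\label{clt}
On both lattices, $d_W(\widetilde\cN_L,Z)\to0$ as $L\to\infty$, where $Z$ is a standard Gaussian variable. In particular $\widetilde\cN_L$ converges in distribution to $Z$.
\end{theorem}

\begin{proof}
By Lemma \ref{energy}, $\widetilde\cE_L$ converges in law to $Z$. Its second moment equals one, so it also converges in $d_W$. Since $Z$ is symmetric,
\[
d_W(\widetilde\cN_L,Z)\le\|\widetilde\cN_L+\widetilde\cE_L\|_{L^2}+d_W(\widetilde\cE_L,Z),
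\]
and the first term equals $\sqrt{2+2\Corr(\cN_L,\cE_L)}$, which vanishes in the limit by Theorem \ref{main}.
\end{proof}

\begin{remark}
Theorem \ref{main} has two ingredients of a different nature:
\begin{enumerate}[i)]
\item the clusters of each scale have a projection on the energy, and these projections, as well as the remainders, are summable over the scales;
\item the projections do not cancel. They all have the same sign, and on the triangular lattice their sum can be computed.
\end{enumerate}
Apart from the value of $\lambda$, the proof applies unchanged if clusters are counted with a bounded, nonnegative, translation-invariant weight depending on their shape and not identically zero. On the square lattice we obtain $\lambda$ only as a convergent series. We do not treat boundary conditions imposed on $\partial D_L$.
\end{remark}

\subsection{Discussion: cluster counts, full correlation and Nienhuis' curve}

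For Bernoulli percolation, the Central Limit Theorem for the number of clusters goes back to Cox and Grimmett \cite{CG}. Zhang \cite{Zha} and Penrose \cite{Pen} proved it for all parameters, including the critical one, with a variance of the order of the volume. Their martingale method was extended in \cite{BMM} to smooth Gaussian fields with rapidly decaying correlations. McAuley and Muirhead \cite{MM} treated the strongly correlated Gaussian free field on $\mathbb{Z}^d$, $d\ge3$, by a Wiener chaos expansion of the cluster count.

For the critical planar Ising model, limit theorems are available for the magnetization \cite{CGN} and for the energy \cite{DeC,Jia}. Gheissari, Hongler and Park \cite{GHP} related the probability of any fixed spin pattern on the square lattice to the spin and energy fields. Topological statistics of the clusters are also used as numerical probes of the transition; see \cite{Chan}, where the exact formulae concern the Euler characteristic, a local quantity. To our knowledge, neither the order of the variance nor the limit law of the number of clusters was known at the critical temperature. The difficulty is that one must control patterns of unbounded size, and then exclude a cancellation among them.

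Deducing a Central Limit Theorem from full correlation with one explicit term of a chaos expansion is the method used for nodal lengths in \cite{MRW} and for critical points in \cite{CM}, in the setting of random spherical harmonics. The Ising field is not Gaussian, but its domain walls are described by anticommuting Gaussian variables, and we use the chaos expansion in those. The main estimate, Proposition \ref{cov}, shows that a bounded observable of diameter $r$ projects on the energy with a coefficient $O(r^{2-\delta})$, for some $\delta>0$. A box of side $r$ contains on average a bounded number of clusters of diameter about $r$, so these clusters contribute $O(r^{-\delta})$ per unit area.

On the triangular lattice, the boundaries of the clusters form the loop $O(n)$ model with $n=1$, in which a configuration has weight $x^{\text{length}}n^{\text{number of loops}}$. Nienhuis \cite{Nie} predicted that this model is critical at
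\begin{equation}\label{nien}
x_c(n)=\frac1{\sqrt{2+\sqrt{2-n}}},\qquad\text{and we note that}\qquad \frac{d\log x_c}{dn}\Big|_{n=1}=\frac1{12};
\end{equation}
see \cite{DGPS} for rigorous results along this curve. Theorem \ref{main} says that, at the Ising point, the tangent to Nienhuis' curve is the only direction in the $(n,x)$-plane whose conjugate observable has no logarithmic divergence. Our proof uses no information about the phase diagram for $n\neq1$.

\subsection{Plan of the paper}

Section \ref{chaos} introduces the dimer representation and the chaos expansion, and proves the covariance estimate. Section \ref{proof} contains the proof of \eqref{red}. The sign of the projection coefficients is found in Section \ref{sign}, and their sum on the triangular lattice is evaluated in Section \ref{value}. Four auxiliary lemmas are proved in Appendix \ref{app}. Constants $c,C$ may change from line to line and depend only on the lattice and on $D$.

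\section{Dimer Representation and the Chaos Expansion}\label{chaos}

The two lattices can be handled together. If $\G$ is the square lattice, add a diagonal to each square, always in the same direction. In either case we get a triangulation whose faces are translates of a triangle with angles $\theta_0,\theta_1,\theta_2$ (\emph{black} faces) or of its point reflection (\emph{white} faces). An edge $e$ opposite to $\theta_j$ has \emph{type} $j\in\mathbb{Z}/3\mathbb{Z}$ and weight $x_e=x_j=\tan(\theta_j/2)$. Edges of $\G$ have weight $x$ and diagonals have weight $1$, so the model is unchanged. Note that
\begin{equation}\label{crit}
x_0x_1+x_1x_2+x_2x_0=1 .
\end{equation}
We extend $\omega$ to the diagonals and identify each edge with its dual edge. Then $\omega$ is an even subgraph of the hexagonal graph whose vertices are the faces.

A \emph{triangle of size $r$} is a lattice translate of a black face dilated by the integer $r$. Its \emph{legs} are the $3r$ edges on its boundary, and its other edges are \emph{inner}. The faces of the triangle that carry a leg are black. For a triangle $\Delta$, let $\E^\xi_\Delta$ be the Ising expectation with spins $\xi$ on $\partial\Delta$, and let $\E_\Delta=\E^+_\Delta$. For a function $f$ of the variables $\omega_e$ on the inner edges of $\Delta$, put
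\[
\|f\|_\Delta=\max_\xi\E^\xi_\Delta|f| .
\]

We recall Fisher's dimer representation \cite{Fis}; see \cite{Kas,Ken,CCK} for the Pfaffian formalism. The vertices of the Fisher graph are the pairs $u=(v,j)$, with $v$ a face and $j$ a type, and $u$ is located at the centroid of $v$. The three vertices of a face are joined by \emph{short} edges. A \emph{long} edge joins $u=(v,j)$ to $\bar u=(v',j)$, where $v'$ is the face across the edge of type $j$. Let $K$ be the antisymmetric matrix supported on these edges with
\[
K((v,j),(v,j+1))=\sqrt{x_jx_{j+1}},\qquad K(u,\bar u)=1\ \text{ if $u$ is black.}
\]
This is a Kasteleyn matrix: when the types increase clockwise, each triangle and each $12$-gon of the Fisher graph has three clockwise edges.

Let $U(\Delta)$ be the set of Fisher vertices in the faces of $\Delta$. The long edge of a leg $e$ has endpoints $u_e\in U(\Delta)$ and $\bar u_e\notin U(\Delta)$. We write $\partial U(\Delta)$ for the set of all the $u_e$ and $\bar u_e$.

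For a triangle $\Lambda$, let $K_\Lambda$ be the restriction of $K$ to $U(\Lambda)\cup\partial U(\Lambda)$. To a matching $\fm$ of this graph we attach its weight $\mathrm{wt}(\fm)=\prod_{uu'\in\fm}|K(u,u')|$ and the set $\gamma(\fm)$ of edges of $\Lambda$ whose long edge is \emph{not} in $\fm$. The map $\fm\mapsto\gamma(\fm)$ is a weight-preserving bijection from perfect matchings to even subgraphs of the inner edges. We call the total weight $Z_\Lambda$, and put $G_\Lambda=K_\Lambda^{-1}$.

Let $(\chi_u)$ be Grassmann variables, and let $\langle\cdot\rangle_\Lambda$ be the normalized Berezin integral against $\exp(-\frac12\chi\cdot K_\Lambda\chi)$. Then $\langle\chi_u\chi_{u'}\rangle_\Lambda=G_\Lambda(u,u')$ and Wick's formula holds. We fix an order on the vertices and write $\chi_T$ for the ordered product over $T$. Given $f$ as above, express it as a multilinear polynomial in the $1-\omega_e$. Replace each $1-\omega_e$ by $-\chi_u\chi_{\bar u}$, where $u$ is the black end of the long edge of $e$, and call the result $O_f$. Expanding the exponential gives, for $\Delta\subseteq\Lambda$ and $T\subseteq\partial U(\Delta)$,
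\begin{equation}\label{dimer}
\langle O_f\chi_T\rangle_\Lambda=\frac1{Z_\Lambda}\sum_{\fm}\varepsilon(\fm)\,\mathrm{wt}(\fm)f(\gamma(\fm)).
\end{equation}
Here $\fm$ runs over the perfect matchings of the graph with $T$ removed, and the signs $\varepsilon(\fm)$ do not depend on $f$. For $T=\emptyset$ all signs are $+1$ by Kasteleyn's theorem, so $\langle O_f\rangle_\Lambda=\E_\Lambda f$.

Two facts are proved in Appendix \ref{app}. First (Lemma \ref{monomer}), there is $\delta\in(0,1/2)$ such that, if $\Delta\subseteq\Lambda$ has size $r$, then
\begin{equation}\label{mono}
\sum_{T\subseteq\partial U(\Delta),\,|T|=2k}|\langle O_f\chi_T\rangle_\Lambda|\le\|f\|_\Delta\frac{(C\rho)^k}{k!},\qquad \rho:=r^{2-\delta}.
\end{equation}
Second (Lemma \ref{green}), as $\Lambda$ exhausts the plane, $G_\Lambda$ converges to a translation-invariant matrix $G$ with $KG=I$ and
\begin{equation}\label{Gas}
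G(u,u')=\pm\frac1{2\pi}\re\frac{h(u)h(u')}{z}+O(|z|^{-2}),
\end{equation}
where $z\in\mathbb{C}$ is the displacement from $u'$ to $u$ and the sign is fixed. The function $h$ is translation invariant and satisfies $Kh=0$. For black $u$ we have $h(\bar u)=-ih(u)$, and $h(u)^2$ is the corresponding side of the black face, the three sides being oriented cyclically. We drop the index $\Lambda$ for infinite-volume limits.

We can now define the chaos expansion. For a second family $(\eta_u)$ of Grassmann variables, write
\[
\Phi_f(\eta)=\langle O_f(\chi+\eta)\rangle=\sum_{S}\hat f(S)\,\eta_S .
\]
Equivalently, $O_f=\sum_S\hat f(S):\!\chi_S\!:$ in terms of Wick products. The terms with $|S|=2k$ form the chaos component of order $2k$, and odd orders are absent. Suppose that $f$ and $f'$ depend on disjoint sets of edges. Sorting the pairings in Wick's formula according to the variables paired between $O_f$ and $O_{f'}$, we get
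\begin{equation}\label{wick}
\Cov(f,f')=\sum_{k\ge1}(-1)^k\sum_{|S|=|S'|=2k}\hat f(S)\,\hat{f'}(S')\det G(S,S').
\end{equation}
The \emph{projection coefficient} of $f$ is
\[
\alpha(f)=\sum_{u<u'}\hat f(\{u,u'\})\,\im\big(h(u)\overline{h(u')}\big).
\]
It is linear in $f$, invariant under the lattice translations $\tau_z$, and zero on constants. Using $\langle\cdot\rangle_\Lambda$ we define $\alpha_\Lambda(f)$ in the same way. For a fixed $f$ it is a polynomial in finitely many entries of $G_\Lambda$, and it converges to $\alpha(f)$. Since $O_{\omega_e}=1+\chi_u\chi_{\bar u}$,
\begin{equation}\label{aomega}
\alpha_\Lambda(\omega_e)=\alpha(\omega_e)=|h(u)|^2=1\qquad\text{for every edge $e$ of $\G$.}
\end{equation}

The coefficients $\hat f(S)$ are hard to bound directly. However, they are only ever tested against solutions of $K\varphi=0$, and this lets us move them to the boundary of $\Delta$.

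\begin{proposition}\label{bdry}
Let $f$ depend on the inner edges of a triangle $\Delta$ of size $r$. Let $\eta=\sum_i\zeta_i\varphi_i$, where the $\zeta_i$ are Grassmann variables and the $\varphi_i$ are functions with $K\varphi_i=0$ on $U(\Delta)$. Then, in any $\Lambda\supseteq\Delta$ and in infinite volume,
\begin{equation}\label{shift}
\Phi_f(\eta)=\Big\langle O_f\,\exp\sum_{e\text{ leg of }\Delta}\Big(\tfrac12\eta_{u_e}\eta_{\bar u_e}-\chi_{u_e}\eta_{\bar u_e}-\chi_{\bar u_e}\eta_{u_e}\Big)\Big\rangle .
\end{equation}
Hence there are numbers $c(S)$, $S\subseteq\partial U(\Delta)$, independent of the $\varphi_i$, such that for $k\ge1$
\begin{equation}\label{cS}
\sum_{|S|=2k}\hat f(S)\det(\varphi_i(u))_{i\le2k,\,u\in S}=\sum_{|S|=2k}c(S)\det(\varphi_i(u))_{i\le 2k,\,u\in S}
\end{equation}
and $\sum_{|S|=2k}|c(S)|\le\|f\|_\Delta(C\rho)^k/k!$.
\end{proposition}

\begin{proof}
Let $\eta'=\eta\mathbf 1_{U(\Delta)}$, so that $O_f(\chi+\eta)=O_f(\chi+\eta')$. By shift invariance of the Berezin integral,
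\[
\langle O_f(\chi+\eta')\rangle_\Lambda=\big\langle O_f\exp\big(\chi\cdot K\eta'-\tfrac12\eta'\cdot K\eta'\big)\big\rangle_\Lambda .
\]
The vector $K\eta'$ equals $-\eta_{\bar u_e}$ at $u_e$, equals $-\eta_{u_e}$ at $\bar u_e$, and vanishes elsewhere. This gives \eqref{shift}, which passes to the limit in $\Lambda$.

Write the right-hand side of \eqref{shift} as $\sum_Sc(S)\eta_S$. Comparing the coefficients of $\zeta_1\cdots\zeta_{2k}$ gives \eqref{cS}. The coefficients of degree $2k$ of $\exp(\frac12\sum_e\eta_{u_e}\eta_{\bar u_e})$ have $\ell^1$ norm at most $(3r/2)^k/k!$. Those of the remaining factor are the numbers $\pm\langle O_f\chi_T\rangle$ in \eqref{mono}. The bound follows on multiplying the two series.
\end{proof}

Call $g$ \emph{admissible} for $\Delta$ if $g=f+\sum_es_e\omega_e$, where $f$ and the sum involve only inner edges of $\Delta$, $\|f\|_\Delta\le1$ and $\sum_e|s_e|\le\rho$.

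\begin{proposition}\label{cov}
Let $g,g'$ be admissible for a triangle $\Delta$ of size $r$. Then $|\alpha_\Lambda(g)|\le C\rho$ for all $\Lambda\supseteq\Delta$. Moreover, for every lattice vector $z$ with $|z|\ge10\rho$,
\[
\Big|\Cov(g,\tau_zg')-\frac{\alpha(g)\alpha(g')}{4\pi^2|z|^2}\Big|\le\frac{C\rho^3}{|z|^3}.
\]
\end{proposition}

\begin{proof}
Apart from a constant, $\sum_es_e\omega_e$ contributes only to the second chaos, with coefficients $\pm s_e$. So \eqref{cS} holds for $g$, with $\sum_{|S|=2k}|c(S)|\le(C\rho)^k/k!$ and $S\subseteq U(\Delta)\cup\partial U(\Delta)$. Taking $\varphi_1=\im h$ and $\varphi_2=\re h$ gives
\begin{equation}\label{ac}
\alpha(g)=\sum_{u<u'}c(\{u,u'\})\im\big(h(u)\overline{h(u')}\big),
\end{equation}
and likewise in $\Lambda$. This proves the first claim.

The function $G(\cdot,u')$ is annihilated by $K$ away from $u'$. Applying \eqref{cS} first to $g$ and then to $\tau_zg'$, we may therefore replace the chaos coefficients in \eqref{wick} by the corresponding $c(S)$ and $c'(S')$. All the entries of $G(S,S')$ are $O(1/|z|)$, so Hadamard's inequality gives $|\det G(S,S')|\le(2k)^k(C/|z|)^{2k}$. The terms with $k\ge2$ thus sum to at most
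\[
\sum_{k\ge2}\frac{(2k)^k}{k!^2}\Big(\frac{C\rho}{|z|}\Big)^{2k}\le\frac{C\rho^4}{|z|^4}.
\]
For $k=1$ we use \eqref{Gas} with the displacement frozen at $-z$, which costs $O(r/|z|^2)$ in each entry. The real bilinear form $(p,q)\mapsto\re(pq/z)$ on $\mathbb{C}$ has determinant $-|z|^{-2}$. Hence, for $S=\{u_1<u_2\}$ and $S'=\{u_1'<u_2'\}$,
\[
-\det G(S,S')=\frac{\im\big(h(u_1)\overline{h(u_2)}\big)\,\im\big(h(u_1')\overline{h(u_2')}\big)}{4\pi^2|z|^2}+O\Big(\frac r{|z|^3}\Big).
\]
We sum against $c(S)c'(S')$, and conclude by \eqref{ac} and $r\le\rho$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

For a finite connected set $A$ of sites, let $\partial A$ be the set of edges of $\G$ with exactly one endpoint in $A$. The indicator that $A$ is a cluster is
\[
I_A=\prod_{e\in\partial A}\omega_e\prod_{e\subset A}(1-\omega_e),
\]
where both products are over edges of $\G$. The \emph{scale} of $A$ is the number $r\in\{1,2,4,\dots\}$ with $r\le1+\diam A<2r$, and its \emph{root} is its lexicographically first site.

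Let $Q$ be a half-open fundamental parallelogram spanned by two unit lattice vectors. For $z\in r\G$ we call $z+rQ$ a \emph{block}. It contains $mr^2$ edges of $\G$, where $m=2$ on the square lattice and $m=3$ on the triangular one. Put
\[
\cN_{r,z}=\sum_{A\text{ of scale }r,\text{ rooted in }z+rQ}I_A,\qquad \cE_{r,z}=\sum_{e\in z+rQ}\omega_e .
\]
The clusters counted by $\cN_{r,z}$ lie in the ball $B(z,4r)$.

Let $C_0$ be the constant in Lemma \ref{large}. Let $\Delta_r$ be a triangle of size $C_1r$, with $C_1$ a fixed integer, that contains $B(0,C_0r)$ in its interior. In this section $\rho=(C_1r)^{2-\delta}$. Lemma \ref{large} gives $\|\cN_{r,0}\|_{\Delta_r}\le C$ and $\E\cN_{r,z}^2\le C$. We define
\begin{equation}\label{lam}
\lambda_r=-\frac{\alpha(\cN_{r,0})}{mr^2},\qquad \lambda=\sum_{r}\lambda_r,\qquad g_{r,z}=\cN_{r,z}+\lambda_r\cE_{r,z}.
\end{equation}
By Proposition \ref{cov}, $|\lambda_r|\le Cr^{-\delta}$, so the series converges. Moreover, $g_{r,0}$ is a bounded multiple of an admissible function, and $\alpha(g_{r,0})=0$ by \eqref{aomega}. We shall also use the bound of Lemma \ref{energy}: for every finite set $F$ of edges of $\G$,
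\begin{equation}\label{Fbound}
\Var\Big(\sum_{e\in F}\omega_e\Big)\le C|F|\log(2+\diam F).
\end{equation}

Fix a scale $r\le1+\diam D_L$, and let $J_r$ be the set of $z\in r\G$ with $B(z,4r)\subset D_L$. We claim that
\begin{equation}\label{bulk}
\sd\Big(\sum_{z\in J_r}g_{r,z}\Big)\le CLr^{-\delta}\sqrt{\log 2r}.
\end{equation}
If $X$ is a sum of variables $g_{r,z}$ over a set of diameter at most $Cs$, where $r\le Cs$ and $s\ge2$, then the triangle inequality and \eqref{Fbound} give
\begin{equation}\label{cell}
\sd(X)\le C(s/r)^2+Cr^{-\delta}s\sqrt{\log s}.
\end{equation}
When $\rho>L$, taking $s=L$ proves \eqref{bulk}.

When $\rho\le L$, we cover $D_L$ by $O(L^2/\rho^2)$ cells of a square grid of mesh $10\rho$. By \eqref{cell}, the sum over one cell has variance at most $C(\rho/r)^4\log2r$. So the pairs of equal or touching cells contribute at most $CL^2\rho^2r^{-4}\log2r$ to the variance. For all other pairs we apply Proposition \ref{cov}. Its leading term vanishes, and these pairs contribute at most
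\[
C\frac{L^2}{r^2}\sum_{z\in r\G,\ |z|\ge10\rho}\frac{\rho^3}{|z|^3}\le CL^2\frac{\rho^2}{r^4}.
\]
Since $\rho^2r^{-4}\le Cr^{-2\delta}$, the claim follows.

Now let $\cN_L^{(r)}$ be the number of clusters of scale $r$ contained in $D_L$. By convexity, at most $CL/r$ blocks meet $D_L$ without being indexed by $J_r$. Therefore
\[
\sd\Big(\cN_L^{(r)}-\sum_{z\in J_r}\cN_{r,z}\Big)\le\frac{CL}r,\qquad \sd\Big(\cE_L-\sum_{z\in J_r}\cE_{r,z}\Big)\le C\sqrt{Lr\log L}.
\]
Together with \eqref{bulk}, this yields
\[
\sd\big(\cN^{(r)}_L+\lambda_r\cE_L\big)\le C\Big(Lr^{-\delta}\sqrt{\log2r}+\frac Lr+r^{\frac12-\delta}\sqrt{L\log L}\Big).
\]
Because $0<\delta<1/2$, the sum of the right-hand side over the scales $r\le1+\diam D_L$ is $O(L)$. For larger scales $\cN_L^{(r)}=0$, and the terms $\lambda_r\cE_L$ have total standard deviation $O(L^{1-\delta}\sqrt{\log L})$. This proves \eqref{red}.

By Proposition \ref{neg} below we have $\lambda>0$. The formula for the variance then follows from \eqref{varE}, \eqref{red} and the Cauchy--Schwarz inequality. The correlation is negative for large $L$, and
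\[
1-\Corr^2(\cN_L,\cE_L)\le\frac{\Var(\cN_L+\lambda\cE_L)}{\Var(\cN_L)}=O\Big(\frac1{\log L}\Big).
\]
The value of $\lambda$ on the triangular lattice is given by Proposition \ref{twelfth}. \qed

\section{Sign of the Projection Coefficients}\label{sign}

We now show that there is no cancellation in \eqref{lam}. The argument rests on Griffiths' inequality; a related monotonicity is used for the loop $O(n)$ model in \cite{GM}.

\begin{proposition}\label{neg}
For every finite connected set $A$ we have $\alpha(I_A)<0$. In particular $\lambda>0$.
\end{proposition}

\begin{proof}
Let $F$ be the set of edges of $\G$ that meet $A$, and put $\sigma_e=1-2\omega_e$, the product of the two spins of $e$. Flipping all the spins in $A$ maps the event $\{I_A=1\}$ bijectively to the event that $\omega$ vanishes on $F$. It divides the weight by $x^{|\partial A|}$ and preserves $\omega_{e'}$ for every edge $e'\notin F$ of $\G$. For such $e'$,
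\[
\Cov(I_A,\omega_{e'})=x^{|\partial A|}\,2^{-|F|}\sum_{F'\subseteq F}\Cov\Big(\prod_{e\in F'}\sigma_e,\ \omega_{e'}\Big).
\]
By Griffiths' second inequality, each covariance on the right is nonpositive. Keep only the term $F'=\{e\}$, for some $e\in F$, multiply by $4\pi^2|e'|^2$, and let $e'\to\infty$. Proposition \ref{cov} and \eqref{aomega} give $\alpha(I_A)\le-2x^{|\partial A|}2^{-|F|}$.
\end{proof}

\section{Evaluation of $\lambda$ on the Triangular Lattice}\label{value}

In this section $\G$ is the triangular lattice. We compute the projection coefficient of the total number of clusters in a large triangle, by differentiating Smirnov's parafermionic identity with respect to the loop weight.

\begin{proposition}\label{twelfth}
On the triangular lattice, $\lambda=1/12$.
\end{proposition}

\begin{proof}
Let $\Lambda$ be a triangle of size $R$. Let $\cN_\Lambda$ be the sum of $I_A$ over the connected sets $A$ of interior sites, and let $\cE_\Lambda$ be the sum of $\omega_e$ over the inner edges. Let $\Gamma_0$ be the set of configurations of disjoint loops of the hexagonal lattice in $\Lambda$. For legs $e\ne e'$, let $\Gamma(e,e')$ be the set of configurations made of a self-avoiding path from $e$ to $e'$ and of loops, all mutually disjoint.

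Each loop is the outer boundary of exactly one cluster of interior sites, and conversely. Hence $\cN_\Lambda(\gamma)$ is the number of loops of $\gamma$. The number $|\gamma|$ of hexagonal vertices visited is $\cE_\Lambda(\gamma)$ on $\Gamma_0$ and $\cE_\Lambda(\gamma)+1$ on $\Gamma(e,e')$.

\smallskip
\emph{Step 1: Smirnov's identity.} Let $n=2\cos\vartheta$ with $\vartheta\in[0,\pi]$, so that $1/x_c(n)=2\cos\frac{\pi-\vartheta}4$. Put $\varsigma=\frac{\pi+3\vartheta}{4\pi}$ and $\mathrm{wt}_n(\gamma)=x_c(n)^{|\gamma|}n^{\#\text{loops}}$. Fix a leg $e$. For a mid-edge $p$, let $F(p)$ be the sum of $e^{-i\varsigma W}\mathrm{wt}_n(\gamma)$ over the configurations whose path runs from $e$ to $p$, where $W$ is the total turning angle of the path. Smirnov's identity (\cite{Smi}; see \cite[Lemma 3]{BBDDG}) states that
\[
\sum_{p\sim v}(p-v)F(p)=0
\]
for each hexagonal vertex $v$ in $\Lambda$, the sum being over the three adjacent mid-edges.

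Summing over $v$ leaves only the legs, and gives
\[
\sum_{\Gamma_0}\mathrm{wt}_n=\sum_{e'\ne e}\ \sum_{\Gamma(e,e')}e^{i(1-\varsigma)W}\mathrm{wt}_n .
\]
Here $W=\pm\pi$ if $e'$ is on the same side of $\Lambda$ as $e$, and $W=\pm\pi/3$ otherwise. Let $\Gamma'_e$ and $\Gamma_e$ be the unions of the sets $\Gamma(e,e')$ in these two cases. Taking real parts,
\begin{equation}\label{smi}
\sum_{\Gamma_0}\mathrm{wt}_n=\cos\frac{3(\pi-\vartheta)}4\sum_{\Gamma'_e}\mathrm{wt}_n+\cos\frac{\pi-\vartheta}4\sum_{\Gamma_e}\mathrm{wt}_n .
\end{equation}
At $n=1$ the two cosines are $0$ and $\sqrt3/2$. Thus
\[
\mu_e(\gamma)=\frac{\sqrt3}{2}\,\frac{x^{|\gamma|}}{Z_\Lambda},\qquad\gamma\in\Gamma_e,
\]
is a probability measure.

Now differentiate \eqref{smi} at $n=1$. By \eqref{nien}, the derivative of $\mathrm{wt}_n(\gamma)$ is $(\cN_\Lambda(\gamma)+|\gamma|/12)\,x^{|\gamma|}$. The derivatives of the cosines are bounded, and Lemma \ref{monomer} gives $\sum_{\Gamma_e\cup\Gamma'_e}x^{|\gamma|}\le CR^{1-\delta}Z_\Lambda$. Hence
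\begin{equation}\label{der}
\mu_e(Y)-\E_\Lambda Y=O(R^{1-\delta}),\qquad Y:=\cN_\Lambda+\tfrac1{12}\cE_\Lambda,
\end{equation}
uniformly in $e$.

\smallskip
\emph{Step 2: a probabilistic formula for $\alpha_\Lambda$.} We claim that, for every function $f$ of the inner edges,
\begin{equation}\label{prob}
\alpha_\Lambda(f)=\frac12\sum_{e\text{ leg of }\Lambda}\big(\mu_e(f)-\E_\Lambda f\big).
\end{equation}
We may assume that $\E_\Lambda f=0$. Apply \eqref{shift} with $\Delta=\Lambda$ and $\eta=\zeta_1\im h+\zeta_2\re h$. In the graph of $K_\Lambda$, the only neighbour of $\bar u_e$ is $u_e$. So $\langle O_f\chi_{u_e}\chi_u\rangle_\Lambda$ vanishes for $u\neq\bar u_e$, and it equals $-\E_\Lambda f=0$ for $u=\bar u_e$. The remaining terms of degree two give
\begin{equation}\label{aw}
\alpha_\Lambda(f)=\frac12\sum_{e\ne e'}w(e,e')\langle O_f\chi_{\bar u_e}\chi_{\bar u_{e'}}\rangle_\Lambda,\qquad w(e,e')=-\im\big(h(u_e)\overline{h(u_{e'})}\big).
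\end{equation}
Since $h(u_e)^2$ is a unit vector along the side of $e$, we have $w(e,e')=0$ for legs on the same side, and $|w(e,e')|=\sqrt3/2$ otherwise. The matchings that occur in \eqref{dimer} for $T=\{\bar u_e,\bar u_{e'}\}$ correspond to the configurations $\gamma\in\Gamma(e,e')$, and have weight $x^{|\gamma|}$. Therefore
\begin{equation}\label{signs}
\sum_{e'\neq e}w(e,e')\langle O_f\chi_{\bar u_e}\chi_{\bar u_{e'}}\rangle_\Lambda=\sum_{\gamma\in\Gamma_e}\varepsilon'(\gamma)\mu_e(\gamma)f(\gamma)
\end{equation}
for every $f$, centred or not, with signs $\varepsilon'(\gamma)$ independent of $f$.

To determine the signs, let $h'=h\mathbf 1_{U(\Lambda)}$, and evaluate $h'=G_\Lambda K_\Lambda h'$ at $\bar u_e$. We have $G_\Lambda(\bar u_e,u_{e'})=\mathbf 1_{e=e'}$, and $K_\Lambda h'$ is as in the proof of Proposition \ref{bdry}. This gives
\[
h(\bar u_e)+\sum_{e'\neq e}G_\Lambda(\bar u_e,\bar u_{e'})h(u_{e'})=0 .
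\]
Conjugate this identity, multiply by $h(u_e)$ and take imaginary parts. We find $\sum_{e'}w(e,e')G_\Lambda(\bar u_e,\bar u_{e'})=1$; that is, \eqref{signs} equals $1$ for $f=1$. Since $\mu_e$ is a probability measure, all the signs are $+1$, and \eqref{prob} follows from \eqref{aw}.

By \eqref{der} and \eqref{prob}, $\alpha_\Lambda(Y)=O(R^{2-\delta})$. There are $3R(R-1)/2$ inner edges, so \eqref{aomega} yields
\begin{equation}\label{eighth}
\alpha_\Lambda(\cN_\Lambda)=-\frac{R^2}8+O(R^{2-\delta}).
\end{equation}

\smallskip
\emph{Step 3: passage to infinite volume.} Split $\cN_\Lambda$ according to the scale $r$ and the block of the root. Call a block \emph{interior} if $z+\Delta_r\subseteq\Lambda$. An interior block contributes $\alpha_\Lambda(\cN_{r,z})$, which is $O(r^{2-\delta})$ by Proposition \ref{cov}. There are at most $CR^2/r^2$ interior blocks.

For fixed $r$ their number is asymptotic to $R^2/(2r^2)$, and $\alpha_\Lambda(\cN_{r,z})\to-3r^2\lambda_r$ as the distance from $z$ to $\partial\Lambda$ tends to infinity. By dominated convergence over the scales, the interior blocks contribute $-\frac32\lambda R^2+o(R^2)$.

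At most $CR/r$ other blocks of scale $r$ contribute. Fix $r_0$. For $r\le r_0$, each of them gives a bounded amount, because the entries of $G_\Lambda$ are bounded. Their total is $O_{r_0}(R)$.

Let $f$ be the number of clusters attached to the non-interior blocks with $r>r_0$. Lemma \ref{large} gives $\E_\Lambda f\le CR/r_0$. Under $\mu_e$, conditionally on the path, the loops are the domain walls of the Ising model with plus spins on $\partial\Lambda$ and on all the hexagons that touch the path. So the same lemma gives $\mu_e(f)\le CR/r_0$. By \eqref{prob}, $|\alpha_\Lambda(f)|\le CR^2/r_0$.

Letting $R\to\infty$ and then $r_0\to\infty$, we obtain $R^{-2}\alpha_\Lambda(\cN_\Lambda)\to-\frac32\lambda$. Comparison with \eqref{eighth} gives $\lambda=1/12$.
\end{proof}

\appendix
\section{Auxiliary Lemmas}\label{app}

We use the following consequence of \cite[Theorem 1.1]{DLM}. For the critical random-cluster model with $q=2$ on the square, triangular and hexagonal lattices:
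\begin{itemize}
\item the probability of a connection to distance $r$ is at most $Cr^{-\delta}$, for some $\delta>0$;
\item rectangles of fixed shape are crossed with probability bounded away from $0$ and $1$, uniformly in boundary conditions imposed at a proportional distance.
\end{itemize}
Decreasing $\delta$ if necessary, we assume $\delta<1/2$.

\subsection{Monomers and the inverse Kasteleyn matrix}

Let $Z_\Lambda(T)$ be the total weight of the perfect matchings of the graph of $K_\Lambda$ with $T$ removed.

\begin{lemma}\label{monomer}
Uniformly in $\Lambda$ and $u\ne u'$,
\[
|G_\Lambda(u,u')|\le\frac{Z_\Lambda(\{u,u'\})}{Z_\Lambda}\le C(1+|u-u'|)^{-\delta}.
\]
Moreover, \eqref{mono} holds.
\end{lemma}

\begin{proof}
The first inequality follows from the expansion of the Pfaffian. For $u\in U(\Lambda)$ let $\pi(u)$ be its face, and for a leg $e$ of $\Lambda$ put $\pi(\bar u_e)=\pi(u_e)$. Let $\fm$ be a matching counted by $Z_\Lambda(T)$. The degree of a face $v$ in $\gamma(\fm)$ has the parity of the number of vertices of $T$ in $v$. A leg $e$ of $\Lambda$ belongs to $\gamma(\fm)$ if and only if $\bar u_e\in T$.

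The inner edges of $\gamma(\fm)$ thus form a subgraph $\gamma$ whose odd vertices are the faces that occur an odd number of times in $(\pi(u))_{u\in T}$. This subgraph determines $\fm$, and $\mathrm{wt}(\fm)\le C^{|T|}\prod_{e\in\gamma}x_e$. By the high-temperature expansion,
\[
\frac{Z_\Lambda(T)}{Z_\Lambda}\le C^{|T|}\,\E^*_\Lambda\prod_{u\in T}\sigma^*_{\pi(u)},
\]
where $\sigma^*$ is the Ising model on the faces of $\Lambda$, with free boundary conditions and couplings $\tanh J_e=x_e$. This is the critical model on the hexagonal lattice or, after contracting the edges with $x_e=1$, on the square lattice. Griffiths' inequality and the Edwards--Sokal coupling give $\E^*_\Lambda\sigma^*_v\sigma^*_{v'}\le C(1+|v-v'|)^{-\delta}$, which proves the first statement.

By Newman's Gaussian inequality \cite{New}, a $2k$-point function of $\sigma^*$ is at most the sum, over all pairings, of the products of two-point functions. Hence
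\[
\sum_{T\subseteq\partial U(\Delta),\,|T|=2k}\frac{Z_\Lambda(T)}{Z_\Lambda}\le C^{k}\frac{(2k-1)!!}{(2k)!}\Big(\sum_{u,u'\in\partial U(\Delta)}(1+|u-u'|)^{-\delta}\Big)^k\le\frac{(Cr^{2-\delta})^k}{k!}.
\]
Finally, let $T\subseteq\partial U(\Delta)$, and fix $\gamma(\fm)$ outside the inner edges of $\Delta$. The inner edges of $\Delta$ then have weight proportional to $\prod x_e$ on the subgraphs with a prescribed set of odd vertices, each of which carries a leg of $\Delta$. This is the law of $\omega$ under $\E_\Delta^\xi$ for a suitable $\xi$. So \eqref{dimer} gives $|\langle O_f\chi_T\rangle_\Lambda|\le\|f\|_\Delta Z_\Lambda(T)/Z_\Lambda$, and \eqref{mono} follows.
\end{proof}

\begin{lemma}\label{green}
As $\Lambda$ exhausts the plane, $G_\Lambda$ converges entrywise to a translation-invariant matrix $G$ with $KG=I$. It satisfies \eqref{Gas}, with a function $h$ that has the properties listed there.
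\end{lemma}

\begin{proof}
Put $p_j=\sqrt{x_{j+1}x_{j+2}}$. By \eqref{crit}, $p$ is a unit vector of $\mathbb{R}^3$. The restriction of $K$ to one face is the map $Jq=q\times p$, a rotation by a right angle in the plane $p^\perp$. Choose $q\in\mathbb{C}^3\setminus\{0\}$ with $Jq=iq$. Then $\sum_jq_j^2=0$. Also, $|q_j|^2$ is proportional to $1-p_j^2$, and hence to $\sin\theta_j$.

After normalizing $q$ and applying an isometry of the plane, the numbers $t_j=q_j^2$ are therefore the cyclically oriented sides of the black face. Set $h(v,j)=q_j$ on black faces and $h(v,j)=-iq_j$ on white faces. Then $Kh=0$.

The white neighbours of a black face are displaced from it by $d_j=(t_{j+2}-t_{j+1})/3$. With $H=\diag(e^{iy\cdot d_j})$, the Fourier symbol of $K$ is
\[
\widehat K(y)=\begin{pmatrix}J&H\\-\overline H&J\end{pmatrix}.
\]
Its determinant is $\det(I+HJ\overline HJ)$. Using $\det J=0$ and $\operatorname{adj}J=pp^T$, we find
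\begin{equation}\label{det}
\det\widehat K(y)=2\sum_jp_j^2(1-x_j^2)\big(1-\cos(y\cdot t_j)\big).
\end{equation}
This is a positive multiple of the symbol of the Laplacian of $\G$. Let $a$ be the area of $Q$, and define
\[
G(u,u')=\frac a{4\pi^2}\int\widehat K(y)^{-1}_{uu'}\,e^{iy\cdot z}\,dy,
\]
where the integral is over a period cell and $z$ is the displacement from $u'$ to $u$.

The kernel of the antisymmetric matrix $\widehat K(0)$ is spanned by $h$ and $\bar h$. The linear term of $\widehat K$ at the origin is $K_1=i\left(\begin{smallmatrix}0&M\\M&0\end{smallmatrix}\right)$, with $M=\diag(y\cdot d_j)$. We view $y$ as a complex number. From $\sum_jd_jt_j=0$ and $\sum_j\bar d_jt_j=\pm2ia$ we get
\[
\bar h^TK_1h=0,\qquad h^TK_1h=2\sum_j(y\cdot d_j)t_j=\pm2iay .
\]
Inverting $K_1$ on the kernel gives
\[
\widehat K(y)^{-1}=\pm\frac1{2ia}\Big(\frac{hh^T}{y}+\frac{\bar h\bar h^T}{\bar y}\Big)+\mathcal R(y),\qquad\mathcal R(y)=O(1).
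\]
By Cramer's rule and \eqref{det}, the derivatives of order $l$ of $\mathcal R$ are $O(|y|^{-l})$. A dyadic decomposition around $y=0$ shows that $\mathcal R$ contributes $O(|z|^{-2})$. The Fourier integrals of $1/y$ and $1/\bar y$ over the plane are $2\pi i/z$ and $2\pi i/\bar z$, and \eqref{Gas} follows.

By Lemma \ref{monomer}, every subsequential limit $G'$ of $G_\Lambda$ satisfies $KG'=I$ and decays at infinity. A column of $G'-G$ is annihilated by $K$. Applying the adjugate of $\widehat K$ and using \eqref{det}, we see that each of its six components is harmonic on $\G$. They tend to zero at infinity, so $G'=G$.
\end{proof}

\subsection{Large clusters}

We need the following crossing estimate. Consider a lattice parallelogram whose side lengths are comparable to $r$, with minus boundary conditions at a distance comparable to $r$. For large $r$, it has a path of pluses between two given opposite sides with probability at least $c>0$.

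Indeed, by \cite{DLM}, with probability bounded below the wired random-cluster configuration has an open crossing surrounded by a dual circuit. The cluster of this crossing receives a plus spin with probability $1/2$. (For the triangular lattice see also \cite{DGPS}.)

\begin{lemma}\label{large}
There is $C_0$ with the following property. Consider the critical Ising model on a finite set $V$ of sites, with spins $\xi$ outside $V$. Assume that either all sites of $B(z,C_0r)$ belong to $V$, or $\G$ is triangular and $\xi=+$ on $B(z,C_0r)\setminus V$. Then the number of clusters of diameter at least $r-1$ contained in $B(z,4r)$ has second moment at most $C$.
\end{lemma}

\begin{proof}
We may assume that $r$ is large. There is a family of $O(1)$ lattice parallelograms $\Pi$, of width $\lfloor r/10\rfloor$ and length $20r$, such that each cluster in question contains a \emph{crossing} of one of them, meaning a path in it between its long sides. Let $\Pi'$ be $\Pi$ prolonged by $r$ at both ends, and choose $C_0$ so that $\Pi'\subset B(z,C_0r)$. Let $X^\pm$ be the number of plus, respectively minus, clusters of the restriction of $\sigma$ to $\Pi'$ that contain a crossing of $\Pi$. It suffices to prove that $X^\pm$ have exponential tails.

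Reveal, one at a time, the minus clusters of $\Pi'$ that meet one long side, together with their neighbours in $\Pi'$. Stop when $k$ clusters counted by $X^-$ have been found. Condition on the revealed spins and on all spins outside $\Pi'$. No unrevealed site of $\Pi'$ is adjacent to a revealed minus. Hence turning the revealed minuses into pluses does not change the conditional law of the unrevealed spins.

By the FKG inequality, the modified configuration dominates the Ising model on $\Pi'$ with minus boundary conditions. With probability at least $c$, it therefore has a path of pluses along the middle third of $\Pi$ that joins the short sides. Such a path meets every crossing, so no unrevealed minus crossing exists. Thus $\Pp(X^->k\mid X^-\ge k)\le1-c$.

Under the first assumption, the same bound holds for $X^+$ by symmetry. On the triangular lattice, two crossings in distinct plus clusters are separated by a minus crossing of $\Pi$, and plus crossings disconnect the minus sites of $\Pi'$ on their two sides. So $X^+\le X^-+1$, which settles the second case.
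\end{proof}

\subsection{The energy}

\begin{lemma}\label{energy}
The estimates \eqref{varE} and \eqref{Fbound} hold, and $\widetilde\cE_L$ converges in law to a standard Gaussian variable.
\end{lemma}

\begin{proof}
By Proposition \ref{cov} and \eqref{aomega}, for distinct edges of $\G$,
\[
\Cov(\omega_e,\omega_{e'})=\frac1{4\pi^2|e-e'|^2}+O(|e-e'|^{-3}),
\]
which gives \eqref{Fbound}. The edges have density $m/a$, equal to $2$ on the square lattice and $2\sqrt3$ on the triangular one. If $e\in D_L$ is at distance $s$ from $\partial D_L$, then
\[
\sum_{e'\in D_L}\Cov(\omega_e,\omega_{e'})=\frac m{2\pi a}\log L+O\Big(1+\Big|\log\frac{L}{1+s}\Big|\Big).
\]
Summing over $e$ gives \eqref{varE}, with $\kappa=(m/a)^2/(2\pi)$.

Let $X=\sum_{e\in D_L}(1-\omega_e)$, and let $K'$ be the part of $K$ supported on the long edges of the edges in this sum. With $s=e^t-1$ we have
\[
\E e^{tX}=\big\langle\exp\big(-\tfrac s2\chi\cdot K'\chi\big)\big\rangle=\det(I+sM)^{1/2},
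\]
where $M$ is the restriction of $K'G$ to the endpoints of these long edges. Since $|G(u,u')|\le C/(1+|u-u'|)$, the operator norm of $M$ is $O(L)$, and its squared Hilbert--Schmidt norm is $O(L^2\log L)$. Therefore $|\tr M^k|\le C^kL^k\log L$ for $k\ge2$, while $\tr M=O(L^2)$. Expanding the logarithm of the determinant, we obtain for $|t|\le c/L$
\[
\log\E e^{tX}=t\,\E X+\frac{t^2}2\Var(X)+O(|t|^3L^3\log L).
\]
For $t=\tau/\sd(X)$ with $\tau$ fixed, the error is $O(1/\sqrt{\log L})$. So the moment generating function of $\widetilde X=-\widetilde\cE_L$ converges to $e^{\tau^2/2}$.
\end{proof}

\end{document}
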